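\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bK}{\mathbf{K}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dc}{\mathbin{\scriptstyle\Diamond}}
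\newcommand{\alg}{\mathrm{alg}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Dynamical degree comparison and correspondences in lower degree]{Dynamical degree comparison and correspondences two degrees lower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a dynamical correspondence of a smooth projective variety in any characteristic. Hu and Truong deduced the expected growth of the iterates of $f$ on $\ell$-adic cohomology from their Conjecture $G_r$ and the standard conjecture $D$. We prove that in degree $i$ the first hypothesis can be dropped and the second is needed only in degree $i-2$. This gives the expected growth unconditionally on $H^i$ for $i\le 3$, and on the algebraic part of $H^4$, in every dimension and without algebraic stability. The estimates hold up to a polynomial factor.

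In the other direction, we construct one dynamical correspondence whose iterates on $H^i$ contain the pullbacks on $H^{i-2}$ by all morphisms between two given varieties over a finitely generated field. Beyond the range above, even the finiteness of cohomological dynamical degrees therefore implies a finiteness property of cycle classes for which we know no proof in positive characteristic. The full comparison conjecture remains open.
\end{abstract}

\subjclass[2020]{14G17, 37P25, 14C25, 14F20}
\keywords{dynamical degree, correspondence, \'etale cohomology, standard conjectures, alteration}

\maketitle

\section{Introduction}

Throughout, $\bK$ is an algebraically closed field, $\ell$ is a prime invertible in $\bK$, and $X$ is a smooth projective variety of dimension $n\ge1$ over $\bK$ with an ample divisor $H_X$. We write $H^i(X)$ for \'etale cohomology with $\bQ_\ell$-coefficients, with Tate twists trivialized, and $H^{2k}_{\alg}(X)$ for the $\bQ_\ell$-span of the cycle classes.

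A correspondence of $X$ is an $n$-cycle with rational coefficients on $X\times X$. It is \emph{dynamical} if it is nonzero and effective and each of its components dominates both factors. Graphs of dominant rational maps are the basic examples. Composing two dynamical correspondences over a dense open set and taking the closure gives their dynamical composition $g\dc f$; see \cite[\S3.1]{HT21}. In general $(g\dc f)^*\ne f^*g^*$, so the dynamical iterates $f^{\Diamond m}$ do not act as the powers of one matrix.

For a dynamical correspondence $g$ we put $\deg_k(g)\coloneqq g^*H_X^k\cdot H_X^{n-k}$ and
\[
\delta_{2k}(g)\coloneqq\deg_k(g),\qquad
\delta_{2k+1}(g)\coloneqq\sqrt{\deg_k(g)\deg_{k+1}(g)}.
\]

\subsection{Conjectures on the growth of iterates}

\begin{definition}
Fix an isomorphism $\iota\colon\ol\bQ_\ell\simeq\bC$ and a norm $\|\cdot\|_\iota$ on $H^i(X)\otimes_\iota\bC$. Let $V\subseteq H^i(X)$ be a subspace preserved by all correspondences. For a dynamical correspondence $f$, set
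\[
\chi(f|V)_\iota\coloneqq\limsup_{m\to\infty}\big\|(f^{\Diamond m})^*|_V\big\|_\iota^{1/m},
\qquad
\mu_i(f)\coloneqq\lim_{m\to\infty}\delta_i(f^{\Diamond m})^{1/m}.
\]
The \emph{cohomological} and \emph{numerical dynamical degrees} of $f$ are $\chi_i(f)_\iota\coloneqq\chi(f|H^i(X))_\iota$ and $\lambda_k(f)\coloneqq\mu_{2k}(f)$.
\end{definition}

The limit exists by \cite[Theorem~1.1(1)]{Tru20}. The next conjecture is due to Truong \cite[Questions~2 and~4]{Tru16}. Its odd part is called Dinh's inequality.

\begin{conjecture}[Dynamical Degree Comparison]\label{conj:DDC}
For every dynamical correspondence $f$ of $X$ and every $\iota$,
\[
\chi_{2k}(f)_\iota=\lambda_k(f)\quad\text{and}\quad
\chi_{2k+1}(f)_\iota\le\sqrt{\lambda_k(f)\lambda_{k+1}(f)}.
\]
\end{conjecture}

Hu and Truong proposed a uniform version \cite[Conjecture~1.6]{HT21}.

\begin{conjecture}[Norm Comparison]\label{conj:NC}
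There is a constant $C$ such that $\|g^*|_{H^i(X)}\|_\iota\le C\delta_i(g)$ for all $i$ and all dynamical correspondences $g$ of $X$.
\end{conjecture}

In characteristic zero both statements follow from Hodge theory \cite[Proposition~5.8]{Din05}. Let $D^k(X)$ denote the standard conjecture that numerical and homological equivalence agree in codimension $k$ on $X$. In any characteristic, Hu and Truong showed that $D^n(X\times X)$, together with a quantitative form $G_r$ of the K\"unneth conjecture, implies Conjecture~\ref{conj:NC}. They also showed that Conjecture~\ref{conj:NC} implies Conjecture~\ref{conj:DDC} and the semisimplicity of polarized endomorphisms on cohomology \cite[Theorem~1.11]{HT21}.

\begin{remark}
The closest earlier results in positive characteristic are the following.
\begin{enumerate}[(1)]
\item Xie \cite{Xie24} proved Conjecture~\ref{conj:DDC} for surjective endomorphisms, and hence the generalized Riemann hypothesis of \cite{HT21}. For finite correspondences he proved that the cohomological and numerical spectral radii have the same logarithmic concave hull. Earlier cases are due to Esnault--Srinivas \cite{ES13}, Truong \cite{Tru16} and Hu \cite{Hu19}. In these cases pullback commutes with iteration.
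\item Hu and Truong treated all dynamical correspondences of Kummer surfaces over $\ol\bF_p$, and of abelian varieties over $\ol\bF_p$ for infinitely many $\ell$ \cite[Theorem~1.13]{HT21}. Here $D^n(X\times X)$ is known. They pointed out that in general even the finiteness of $\chi_i(f)_\iota$ was unknown \cite[Remark~1.2]{HT21}.
\item On the numerical side, Hu \cite{Hu26} proved that every dominant rational self-map $f$ satisfies
\begin{equation}\label{eq:Hu}
\deg_k(f^m)=O\big(m^{2k(n-k)}\lambda_k(f)^m\big).
\end{equation}
\end{enumerate}
\end{remark}

\subsection{Main results}

Traces do not see the action of a numerically trivial correspondence, but norms do. This is why bounds on eigenvalues do not settle Conjecture~\ref{conj:DDC} for rational maps. We show that, along the iterates of one correspondence, this difficulty moves from degree $i$ to degree $i-2$. We use the following form of $D$ in a single degree.

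\begin{definition}\label{def:negligible}
A linear map between cohomology groups of smooth projective varieties is \emph{algebraic} if it is induced by a cycle with rational coefficients on their product. Let $E$ be smooth and projective of pure dimension, possibly disconnected. An algebraic endomorphism $c$ of $H^j(E)$ is \emph{negligible} if $\Tr(cd)=0$ for every algebraic endomorphism $d$ of $H^j(E)$. We say that $D_j(E)$ holds if zero is the only negligible endomorphism of $H^j(E)$.
\end{definition}

The conjecture $D^{\dim E}(E\times E)$ implies $D_j(E)$ for all $j$, and $D_j(E)$ is true for $j\le1$; see Lemma~\ref{lem:negligible}.

We say that a subspace $V\subseteq H^i(X)$, preserved by all correspondences, has the \emph{expected growth} if for every dynamical correspondence $f$ and every $\iota$ there is a constant $C$ with
\begin{equation}\label{eq:growth}
\big\|(f^{\Diamond m})^*|_V\big\|_\iota\le C\,m^{2\dim V}\max_{0\le j\le m}\mu_i(f)^{m-j}\,\delta_i(f^{\Diamond j})
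\qquad(m\ge1).
\end{equation}
This implies $\chi(f|V)_\iota\le\mu_i(f)$. If $i=2k$ and $V$ contains $H_X^k$, then $\deg_k(g)=O(\|g^*|_V\|_\iota)$. In that case \eqref{eq:growth} gives $\chi(f|V)_\iota=\lambda_k(f)$, and the limsup is a limit.

\begin{theorem}\label{thm:A}
The following hold.
\begin{enumerate}[{\em (1)}]
\item If $D_{i-2}(E)$ holds for all $E$ of pure dimension $n-1$, then $H^i(X)$ and $H^{2n-i}(X)$ have the expected growth.
\item If $D^{k-1}(E)$ holds for all $E$ of dimension $n-1$, then $H^{2k}_{\alg}(X)$ has the expected growth.
\item If $D_i(X)$ holds, then Conjecture~\ref{conj:NC} holds on $X$ in degree $i$. In particular, $D^n(X\times X)$ alone implies Conjectures~\ref{conj:DDC} and~\ref{conj:NC} on $X$.
\end{enumerate}
\end{theorem}

The drop in degree yields results that assume no conjecture.

\begin{theorem}\label{thm:B}
The space $V$ has the expected growth in each of the following cases.
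\begin{enumerate}[{\em (1)}]
\item $V=H^i(X)$ with $i\le3$ or $i\ge2n-3$.
\item $V=H^4_{\alg}(X)$.
\item $V=H^i(X)$, where $\bK=\ol\bF_q$, the variety $X$ is defined over $\bF_q$, and the following condition holds. List with multiplicity the Frobenius eigenvalues $\theta$ on $V$ for which $\theta/q$ is an algebraic integer. Then no ratio of two different members of the list is a root of unity.
\end{enumerate}
In particular, if $n\ge 2$, every dynamical correspondence $f$ of $X$ satisfies
\[
\chi_2(f)_\iota=\lambda_1(f),\qquad
\chi_3(f)_\iota\le\sqrt{\lambda_1(f)\lambda_2(f)},\qquad
\chi(f|H^4_{\alg}(X))_\iota=\lambda_2(f).
\]
\end{theorem}

\begin{remark}
\begin{enumerate}[(1)]
\item Theorem~\ref{thm:B} covers every degree on a threefold, and every degree but the middle one on a fourfold.
\item For a dominant rational map, \eqref{eq:Hu} and \eqref{eq:growth} give $\|(f^m)^*|_V\|_\iota=O(m^a\mu_i(f)^m)$, where $a$ depends only on $n$ and $\dim V$.
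\item For the Frobenius endomorphism, \eqref{eq:growth} without the factor $m^{2\dim V}$ is equivalent to semisimplicity on $V$. This is open already for $V=H^2(X)$.
\end{enumerate}
\end{remark}

We do not prove Conjecture~\ref{conj:DDC} in general for $4\le i\le2n-4$. Our last theorem shows that information in degree $i-2$ is unavoidable there.

\begin{theorem}\label{thm:C}
Suppose that $\bK$ has infinite transcendence degree over its prime field. Let $A$ and $B$ be smooth projective geometrically irreducible varieties over a finitely generated subfield $\bk\subset\bK$. Then there exist a smooth projective variety $X$ over $\bK$, a dynamical correspondence $f$ of $X$, and for each $j$ algebraic maps
\[
\eta\colon H^j(B_\bK)\to H^{j+2}(X),\qquad \zeta\colon H^{j+2}(X)\to H^j(A_\bK)
\]
with the following property. For every $\bk$-morphism $\varphi\colon A\to B$ there are $m\ge1$ and $c\in\bQ^\times$ such that
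\[
\zeta\circ(f^{\Diamond m})^*\circ\eta=c\,\varphi^*.
\]
\end{theorem}

A subset of a finite-dimensional $\bQ_\ell$-vector space has \emph{finite transcendence degree} if the coordinates of its elements generate a field of finite transcendence degree over $\bQ$. This does not depend on the basis.

\begin{corollary}\label{cor:D}
Let $\bK$, $\bk$, $A$ and $B$ be as in Theorem~\ref{thm:C}.
\begin{enumerate}[{\em (1)}]
\item Suppose that $\chi_{j+2}(f)_\iota<\infty$ for all $X$ over $\bK$, all $f$ and all $\iota$. Then the set of pullbacks on $H^j$ by the $\bk$-morphisms $A\to B$ has finite transcendence degree.
\item Suppose that $\chi(f|H^{2k+2}_{\alg}(X))_\iota<\infty$ for all $X$ over $\bK$, all $f$ and all $\iota$. Then the set of classes of all codimension $k$ cycles on $A_\bK$ has finite transcendence degree.
\end{enumerate}
\end{corollary}

\begin{remark}
For algebraic classes we thus have the following chain, each statement being taken for all varieties over $\bK$:
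\[
D^k\ \Longrightarrow\ \text{expected growth on }H^{2k+2}_{\alg}\ \Longrightarrow\
\begin{array}{c}\text{codimension $k$ cycle classes have}\\ \text{finite transcendence degree.}\end{array}
\]
In positive characteristic we know no proof of the last statement for any $k\ge2$. Nor do we know one for the conclusion of Corollary~\ref{cor:D}(1) with $j=2$ and $A=\bbP^1$, which concerns the classes of rational curves on $B$. Extending Theorem~\ref{thm:B} to $H^4$ or to $H^6_{\alg}$ would settle one of these questions.
\end{remark}

\subsection{Outline}

Section~\ref{sec:prelim} bounds traces by degrees, using Xie's idea of twisting by powers of Frobenius. Section~\ref{sec:dyn} contains the two main constructions. The first is an identity showing that a two-sided second difference of the iterates factors through degree $i-2$. The second is the correspondence of Theorem~\ref{thm:C}. The proofs are completed in Section~\ref{sec:proofs}.

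\section{Preliminaries on correspondences}\label{sec:prelim}

We follow \cite{Ful98} for intersection theory. A correspondence $h$ acts by $h^*\gamma=\pr_{1*}(\cl(h)\cup\pr_2^*\gamma)$. The spectral radius is denoted by $\rho$.

\subsection{Degrees}

We use four known facts. The constants depend only on the polarized varieties, the morphism and the norm involved.
\begin{enumerate}[(F1)]
\item For any norm on correspondences modulo numerical equivalence, every effective $h$ satisfies $\|h\|\le C\max_k\deg_k(h)$ \cite[\S2.1]{HT21}.
\item If $g$ is an irreducible dynamical correspondence, the sequence $\deg_k(g)$ is positive and log-concave. This is the Khovanskii--Teissier inequality; see \cite[Lemma~4.7]{HT21}.
\item Dynamical correspondences satisfy $\deg_k(g\dc f)\le C\deg_k(g)\deg_k(f)$ \cite[proof of Theorem~1.1(1)]{Tru20}.
\item Let $\pi\colon Y\to X$ be a generically finite surjective morphism of smooth projective varieties, finite and flat over a dense open set $U$. For a dynamical correspondence $g$ of $X$, let $g_Y$ be the closure in $Y\times Y$ of the flat pullback of $g|_{U\times U}$. Then $g_Y$ is dynamical and $\deg_k(g_Y)\le C\deg_k(g)$ \cite[Lemma~3.11]{HT21}.
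\end{enumerate}

\subsection{Traces}

\begin{lemma}\label{lem:reduction}
There are a prime $p\ne\ell$, a polarized smooth projective variety $X_0$ over $\ol\bF_p$, and an isomorphism $H^\bullet(X)\simeq H^\bullet(X_0)$ with the following property. For every correspondence $h$ of $X$ there is a correspondence $h_0$ of $X_0$ with the same action on cohomology and the same degrees, and $h_0$ is effective if $h$ is.
\end{lemma}

\begin{proof}
Spread out $(X,H_X)$ to a smooth projective family $\mathcal X$ with geometrically connected fibers over a finitely generated subring $R\subset\bK$ containing $1/\ell$. Choose a homomorphism $R\to\ol\bF_p$. By Chevalley's extension theorem it extends to a place $\cO\to\ol\bF_p$, where $\cO\supseteq R$ is a valuation ring of $\bK$. As $\bK$ is algebraically closed, $\cO$ is strictly henselian with residue field $\ol\bF_p$. Let $X_0$ be the special fiber. Smooth and proper base change identifies the cohomology rings of $X$ and $X_0$, and those of their squares.

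Let $Z\subset X\times X$ be a subvariety of dimension $n$. By properness, the corresponding $\bK$-point of the Hilbert scheme of $\mathcal X\times_R\mathcal X$ extends to an $\cO$-point. Let $Z_0$ be the $n$-cycle of the special fiber, which is effective. The structure sheaf of the universal subscheme is a perfect complex, and its $n$-th Chern character restricts to the cycle class on each geometric fiber. Hence $Z$ and $Z_0$ have the same class. Extend by linearity.
\end{proof}

The next proposition combines the Frobenius twist of \cite{Xie24} with the log-concavity argument of \cite[Lemma~4.8]{HT21}. Jannsen's semisimplicity theorem makes the constants uniform.

\begin{proposition}\label{prop:trace}
Algebraic endomorphisms of $H^i(X)$ have rational traces. There is a constant $C_0$, and for each algebraic endomorphism $d$ of $H^i(X)$ a constant $C_d$, such that every dynamical correspondence $g$ of $X$ satisfies
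\[
\rho(g^*|_{H^i(X)})\le C_0\,\delta_i(g)\quad\text{and}\quad
|\Tr(g^*d)|\le C_d\,\delta_i(g).
\]
\end{proposition}

\begin{proof}
Take $X_0$ as in Lemma~\ref{lem:reduction}. Let $\cN$ be the complexified algebra of its correspondences modulo numerical equivalence. By \cite{Jan92}, $\cN$ is a finite product of matrix algebras. We give it the maximum of the operator norms of the factors.

Choose $\bF_q$ over which $X_0$, its polarization and a set of cycles spanning $\cN$ are defined. The Frobenius endomorphism $\Phi$ commutes with these cycles, so it is central in $\cN$. By \cite{Del74}, its characteristic polynomial $P_i$ on $H^i(X_0)$ has integer coefficients and roots of modulus $q^{i/2}$. By \cite[Theorem~2]{KM74}, the K\"unneth projector $\pi_i$ is a polynomial in $\Phi$ over $\bQ$. Thus $\pi_i$ is a central idempotent of $\cN$ with $P_i(\Phi)\pi_i=0$. It follows that $\Phi$ acts on each simple factor of $\pi_i\cN$ as a scalar of modulus $q^{i/2}$.

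Let $h$ be effective and $s\in\bZ$. Then $\Phi^s\circ h$ is the class of an effective cycle, namely $(1\times\Phi^s)_*h$ for $s\ge0$ and the flat pullback $q^{ns}(1\times\Phi^{-s})^*h$ for $s<0$. Its $k$-th degree is $q^{sk}\deg_k(h)$. By (F1),
\begin{equation}\label{eq:twist}
q^{si/2}\|\pi_ih\|=\|\pi_i\Phi^sh\|\le C\max_kq^{sk}\deg_k(h).
\end{equation}
After multiplying $C$ by $q^n$, the inequality between the outer terms holds for all real $s$.

Let $g$ be an irreducible dynamical correspondence of $X$, and take $h=g_0$. Choose $k\le n-1$ with $2k\le i\le2k+2$, and choose $s$ with $q^s=\deg_k(g)/\deg_{k+1}(g)$. By (F2) the maximum in \eqref{eq:twist} is attained at both $k$ and $k+1$. We obtain
\begin{equation}\label{eq:numerical}
\|\pi_ig_0\|\le C\,\delta_i(g).
\end{equation}
The function $\delta_i$ is homogeneous, and it is superadditive by the Cauchy--Schwarz inequality. So \eqref{eq:numerical} holds for all dynamical $g$.

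Finally, $\tau(h)\coloneqq\Tr(h^*|_{H^i(X_0)})$ is, up to sign, the intersection number of $h$ with a K\"unneth projector. It is therefore rational, and it defines a linear form on $\cN$ with $\tau(h)=\tau(\pi_ih)$. Consequently
\[
|\tau(hg_0)|\le\|\tau\|\,\|h\|\,\|\pi_ig_0\|,\qquad
|\tau(g_0^m)|\le\|\tau\|\,\|\pi_ig_0\|^m.
\]
Since $\rho(g^*|_{H^i(X)})=\limsup_m|\tau(g_0^m)|^{1/m}$, both bounds follow from \eqref{eq:numerical}.
\end{proof}

\subsection{Negligible endomorphisms}

In this subsection $E$ is as in Definition~\ref{def:negligible}.

\begin{lemma}\label{lem:negligible}
\leavevmode
\begin{enumerate}[{\em (1)}]
\item Negligible endomorphisms are nilpotent.
\item $D^{\dim E}(E\times E)$ implies $D_j(E)$ for all $j$.
\item $D_j(E)$ holds for $j\le1$.
\item If $D^k(E)$ holds, every negligible endomorphism of $H^{2k}(E)$ vanishes on $H^{2k}_{\alg}(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
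If $c$ is negligible, then $\Tr(c^m)=0$ for all $m\ge1$, which gives (1). The negligible endomorphisms thus form a nil ideal in the $\bQ$-algebra $R_j$ of algebraic endomorphisms of $H^j(E)$. So $D_j(E)$ holds whenever $R_j$ is semisimple.

In (2), $R_j$ is a quotient of the opposite algebra of numerical correspondences, which is semisimple \cite{Jan92}. In (3), $R_0$ is a matrix algebra over $\bQ$. The algebra $R_1$ is $\End((\Pic^0_E)_{\mathrm{red}})\otimes\bQ$ by the theory of the Picard motive \cite[\S4]{Sch94}, and it is semisimple by Poincar\'e reducibility.

For (4), let $Z$ be a cycle of codimension $k$ and $W$ a cycle of dimension $k$. The map $d\colon\gamma\mapsto(\gamma\cdot W)\cl(Z)$ is algebraic. Hence $c(\cl(Z))\cdot W=\Tr(cd)=0$. So $c(\cl(Z))$ is the class of a numerically trivial cycle, and it vanishes by $D^k(E)$.
\end{proof}

\begin{lemma}\label{lem:control}
Let $L$ be a $\bQ$-linear map from the algebraic endomorphisms of $H^j(E)$ to a normed complex vector space. Suppose that $L$ vanishes on the negligible ones. Then there are algebraic endomorphisms $d_1,\dots,d_s$ and a constant $C$ such that
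\[
\|L(c)\|\le C\max_t|\Tr(cd_t)|\quad\text{for all }c.
\]
\end{lemma}

\begin{proof}
Choose $d_1,\dots,d_s$ with the same $\bQ_\ell$-span as all the algebraic endomorphisms. By Proposition~\ref{prop:trace}, applied to the components of $E$, the map $c\mapsto(\Tr(cd_t))_t$ takes values in $\bQ^s$. Its kernel is the set of negligible endomorphisms. So $L$ factors through a $\bQ$-linear map on a subspace of $\bQ^s$, and such a map is bounded.
\end{proof}

\section{Two constructions with dynamical correspondences}\label{sec:dyn}

\subsection{The second difference}

It is classical that the failure of $(g\dc f)^*=f^*g^*$ is carried by exceptional loci; see for instance the push-pull formula of \cite{DF01}. We measure this failure on both sides at once. The resulting error passes through a fixed variety of dimension $n-1$ both before and after the variable correspondence. The factorization through divisors is the argument of Bloch and Srinivas \cite{BS83}.

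\begin{proposition}\label{prop:difference}
Let $F$ be a dynamical correspondence of $X$. There are a generically finite surjective morphism $\pi\colon Y\to X$ with $Y$ smooth and projective, a smooth projective $E$ of pure dimension $n-1$, and algebraic maps
\[
H^i(X)\xrightarrow{\ \beta\ }H^{i-2}(E)\xrightarrow{\ \alpha_0\ }H^i(Y),\qquad
H^i(Y)\xrightarrow{\ \beta_0\ }H^{i-2}(E)\xrightarrow{\ \alpha\ }H^i(X)
\]
such that, for every dynamical correspondence $g$ of $X$, we have on $H^i(X)$
\begin{equation}\label{eq:difference}
(F\dc g\dc F)^*-F^*(F\dc g)^*-(g\dc F)^*F^*+F^*g^*F^*=\alpha\,(\beta_0\,g_Y^*\,\alpha_0)\,\beta.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a Galois alteration.} The function field of a component of $F$ is a finite extension of $\bK(X)$ in two ways, one for each projection. Embed all these extensions in one finite normal extension $M$ of $\bK(X)$. The normalization of $X$ in $M$ then has rational maps to the components of $F$. Take the closure of the joint graph of these maps and of their translates under $\Aut(M/\bK(X))$. This is a projective model of $M$ on which the group acts and all the maps are morphisms.

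De Jong's theorem \cite[Theorem~7.3]{dJ96} gives an equivariant alteration of this model by a smooth projective variety $Y$ with a finite group $G\subseteq\Aut(Y)$, such that the extension of fields of invariants is purely inseparable. Let $\pi\colon Y\to X$ be the induced map and $e$ its degree. Then $\pi$ is $G$-invariant and $\bK(Y)^G/\bK(X)$ is purely inseparable. Hence there is a dense open $U\subseteq X$ over which $\pi$ is finite and flat and its fibers are $G$-orbits.

By construction there are generically finite morphisms $q_a,q'_a\colon Y\to X$ and positive rational numbers $c_a,c'_a$ with
\[
F=\sum_ac_a\,(\pi,q_a)_*[Y]=\sum_ac'_a\,(q'_a,\pi)_*[Y].
\]
Put $R=\sum_ac_aq_a^*$ and $S=\sum_ac'_aq'_{a*}$. Then $F^*=\pi_*R=S\pi^*$.

\emph{Step 2: the exceptional projector.} On $H^i(Y)$ set
\[
\Sigma=\frac1{|G|}\sum_{\sigma\in G}\sigma^*,\qquad\Pi=\frac1e\,\pi^*\pi_*,\qquad P=\Sigma-\Pi.
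\]
We have $\Sigma\Pi=\Pi\Sigma=\Pi$. The operator $P$ is induced by the cycle class
\[
\frac1{|G|}\sum_{\sigma\in G}\Gamma_\sigma-\frac1e(\pi\times\pi)^*\Delta_X.
\]
On $\pi^{-1}(U)\times Y$, the pullback of $\Delta_X$ is the cycle of $\pi^{-1}(U)\times_U\pi^{-1}(U)$. This cycle is supported on the graphs $\Gamma_\sigma$, is invariant under $G\times G$, and has degree $e$ over the first factor. So it equals $(e/|G|)\sum_\sigma\Gamma_\sigma$.

By the localization sequence for Chow groups, $P$ is therefore induced by a cycle $W$ supported on $D\times Y$, for some divisor $D\subset Y$. Let $E$ be the disjoint union of smooth projective alterations of the components of $D$, with its map $\epsilon\colon E\to Y$. With rational coefficients we can write $W=(\epsilon\times1)_*W'$. Hence
\[
P=\alpha_0\beta_0,\qquad\text{where }\beta_0=W'^*\colon H^i(Y)\to H^{i-2}(E)\text{ and }\alpha_0=\epsilon_*.
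\]

\emph{Step 3: the identity.} For generically finite morphisms $q,q'\colon Y\to X$ we have
\[
(\pi,q)_*[Y]\dc g\dc(q',\pi)_*[Y]=(q'\times q)_*g_Y.
\]
Indeed, both sides are computed from the fiber product $Y\times_Xg\times_XY$ over dense open sets. The right-hand side acts as $q'_*g_Y^*q^*$. Since $(\pi,\pi)_*[Y]=e\Delta_X$, we get
\begin{align*}
(F\dc g\dc F)^*&=S\,g_Y^*\,R,&(F\dc g)^*&=e^{-1}\pi_*\,g_Y^*\,R,\\
(g\dc F)^*&=e^{-1}S\,g_Y^*\,\pi^*,&g^*&=e^{-2}\pi_*\,g_Y^*\,\pi^*.
\end{align*}
Thus the left-hand side of \eqref{eq:difference} is $S(1-\Pi)g_Y^*(1-\Pi)R$. The cycle $g_Y$ is invariant under $G\times G$, so $g_Y^*=\Sigma g_Y^*\Sigma$. The expression therefore equals $SPg_Y^*PR$. Take $\alpha=S\alpha_0$ and $\beta=\beta_0R$.
\end{proof}

\subsection{A correspondence that enumerates morphisms}\label{subsec:universal}

We now construct the data of Theorem~\ref{thm:C}. The idea is that words in finitely many elementary maps can write down the polynomials defining any morphism $A\to B$. A counter then singles out one word at each time $m$.

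Enlarging $\bk$, we assume that it is infinite. Put $a=\dim A$. Fix projective embeddings of $A$ and $B$ over $\bk$, such that none of the homogeneous coordinates $x_0,x_1,\dots$ vanishes identically on $A$. Call a $\bk$-morphism $A\to B$ \emph{polynomial} if it is given by forms over $\bk$ of one degree with no common zero on $A$.

Let $\varphi$ be any $\bk$-morphism. For large $d$, the bundle $\cO_A(d)\otimes\varphi^*\cO_B(-1)$ is generated by $a+1$ general sections, which define $\psi\colon A\to\bbP^a$. Moreover all sections of $\cO_A(d)$ come from forms. So $(\varphi,\psi)$ is polynomial for the Segre embedding of $B\times\bbP^a$, and $\varphi^*=(\varphi,\psi)^*\pr_B^*$. After replacing $B$ by $B\times\bbP^a$, it suffices to treat polynomial morphisms. From now on we work over $\bK$ and put $b=\dim B$ and $\kappa=b+5$.

\emph{A generic projection.} Choose linear forms $l_0,\dots,l_{b+1}$ on the ambient space of $B$ whose coefficients are algebraically independent over $\bk$. Then $\pi=[l_0:\dots:l_b]\colon B\to\bbP^b$ is a finite flat morphism, say of degree $e$. Put $\nu=[l_0:\dots:l_{b+1}]\colon B\to\bbP^{b+1}$. We have
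\begin{equation}\label{eq:generic}
l_0(y)\ne0\quad\text{and}\quad\nu^{-1}(\nu(y))=\{y\}\qquad\text{for all }y\in B(\ol\bk).
\end{equation}
The first assertion is clear. For the second, if $\nu(y')=\nu(y)$ and $y'\ne y$, then all the $l_i$ vanish at some point of the line $yy'$. The cone over $B$ with vertex $y$ is defined over $\ol\bk$ and has dimension at most $b+1$. So $b+2$ generic forms have no common zero on it.

\emph{The variety.} Let $Y=A\times\bbA^{\kappa}$, with affine coordinates $(s,u_0,\dots,u_{b+1},z,z')$. Let $Z=A\times B\times(\bbP^1)^5$, with coordinates $(s,u_0,v,z,z')$ on the last five factors. Both have dimension $n=a+\kappa$. Let $Y^\circ\subset Y$ be the open set $u_0\ne0$. Let $Z^\circ\subset Z$ be the open set where the five coordinates are finite, $u_0\ne0$ and $l_0\ne0$. Define $\varpi\colon Z^\circ\to Y^\circ$ by keeping the point of $A$ and $s,u_0,z,z'$, and setting
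\[
u_i=u_0\,l_i/l_0\quad(1\le i\le b),\qquad u_{b+1}=u_0\,l_{b+1}/l_0+v.
\]
This is a base change of $\pi$, so it is finite and flat of degree $e$.

Fix $y^0\in B$ with $l_0(y^0)\ne0$. The subvarieties
\[
C_1=A\times\{y^0\}\times\{(1,1,1,1,1)\},\qquad C_2=\{v=0,\ z=z'\}
\]
of $Z$ are smooth and disjoint, of codimensions $\kappa$ and $2$. Let $X$ be the blowup of $Z$ along $C_1\sqcup C_2$. Denote its exceptional divisors by $E_1,E_2$ and its projections to $A,B$ by $p_A,p_B$. We define
\[
\eta(\gamma)=E_2\cup p_B^*\gamma,\qquad\zeta(\gamma)=p_{A*}(E_1^{\kappa-1}\cup\gamma).
\]
Let $u^0\in\bK^{b+2}$ be the constant value of $u=(u_0,\dots,u_{b+1})$ on $\varpi(C_1)$.

\emph{The correspondence.} Let $\Xi\subset\bK(A)^\times$ be a finite set containing the functions $x_i/x_0$, generators of the field $\bk$, the coefficients of the $l_i$, and the nonzero coordinates of $u^0$. Let $\Lambda$ be the ring generated by $\Xi$. List as $g_1,\dots,g_r$ the following birational self-maps of $Y$, each of which changes one coordinate:
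\[
s\mapsto\xi^{\pm1}s\quad(\xi\in\Xi),\qquad u_i\mapsto u_i\pm s\quad(0\le i\le b+1).
\]
For $R\in\Lambda^{b+2}$, the map $\tau_R\colon u\mapsto u+sR$ is a nonempty word in the $g_c$. To see this, treat one monomial in $\Xi$ at a time: multiply $s$ by it, add $\pm s$ to $u_i$, and divide $s$ by it again.

Fix $t\in\bK^\times$ which is not a root of unity. For $1\le c\le r$, let $h_c$ be $g_c$ combined with
\[
(z,z')\mapsto(t^cz^r,tz').
\]
Let $h_0$ be the map $z'\mapsto tz'$, which commutes with every $h_c$.

For a dominant rational self-map $h$ of $Y$, form the fiber product of $h\varpi$ and $\varpi$ over a small dense open subset of $Y$. Let $\Gamma(h)$ be the closure of its cycle in $X\times X$. This is a dynamical correspondence. We have $\Gamma(h')\dc\Gamma(h)=e\,\Gamma(h'h)$, since forgetting the middle point is a base change of $\varpi$; compare \cite[Lemma~3.10]{HT21}. We set $f=\sum_{c=0}^r\Gamma(h_c)$. Writing $h_w=h_{c_m}\circ\dots\circ h_{c_1}$ for a word $w=(c_1,\dots,c_m)$, we have
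\begin{equation}\label{eq:words}
f^{\Diamond m}=e^{m-1}\sum_{w\in\{0,\dots,r\}^m}\Gamma(h_w).
\end{equation}

\section{Proofs of main results}\label{sec:proofs}

\subsection{A criterion for the expected growth}

\begin{proposition}\label{prop:criterion}
Let $V\subseteq H^i(X)$ be preserved by all correspondences. Suppose that $\alpha c\beta|_V=0$ whenever $E$ is smooth and projective of pure dimension $n-1$, the maps $\beta\colon H^i(X)\to H^{i-2}(E)$ and $\alpha\colon H^{i-2}(E)\to H^i(X)$ are algebraic, and $c$ is a negligible endomorphism of $H^{i-2}(E)$. Then $V$ has the expected growth.
\end{proposition}

\begin{proof}
Fix $f$ and $\iota$. Write $A_m=(f^{\Diamond m})^*|_V$, $\delta(m)=\delta_i(f^{\Diamond m})$ and $\mu=\mu_i(f)$, where $f^{\Diamond0}=\Delta_X$.

\emph{Step 1: a recursion.} Fix $N\ge1$ and apply Proposition~\ref{prop:difference} to $F=f^{\Diamond N}$. By hypothesis, Lemma~\ref{lem:control} applies to $L(c)=\alpha c\beta|_V$. For every dynamical $g$ it gives
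\[
\|L(\beta_0g_Y^*\alpha_0)\|_\iota\le C\max_t|\Tr(g_Y^*\,\alpha_0d_t\beta_0)|\le C'\delta_i(g_Y)\le C''\delta_i(g).
\]
The second inequality is Proposition~\ref{prop:trace} on $Y$, and the third is (F4). Take $g=f^{\Diamond m}$ and put $T=A_N$. By \eqref{eq:difference}, there is a constant $C_N$ such that
\begin{equation}\label{eq:recursion}
\|A_{m+2N}-TA_{m+N}-A_{m+N}T+TA_mT\|_\iota\le C_N\,\delta(m)\qquad(m\ge0).
\end{equation}

\emph{Step 2: the exponential rate.} For $0\le r<N$, consider the formal series $a(z)=\sum_{j\ge0}A_{r+jN}z^j$ and
\begin{equation}\label{eq:series}
b(z)=(1-zT)\,a(z)\,(1-zT).
\end{equation}
The coefficient of $z^{j+2}$ in $b$ is the operator in \eqref{eq:recursion} with $m=r+jN$. So $b$ converges for $|z|<\mu^{-N}$. Multiplying on both sides by $(1-zT)^{-1}$, we see that $a$ converges for $|z|<1/\max\{\mu^N,\rho(T)\}$. By Proposition~\ref{prop:trace},
\[
\limsup_{m\to\infty}\|A_m\|_\iota^{1/m}\le\max\{\mu,\rho(T)^{1/N}\}\le\max\big\{\mu,(C_0\,\delta(N))^{1/N}\big\}.
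\]
The constant $C_0$ does not depend on $N$. Letting $N\to\infty$ gives $\chi(f|V)_\iota\le\mu$.

\emph{Step 3: the polynomial factor.} Put $M_m=\max_{0\le j\le m}\mu^{m-j}\delta(j)$. Then
\[
M_{m+1}\ge\mu M_m,\qquad M_m^{1/m}\to\mu,\qquad M_{m+j}\le CM_mM_j,
\]
the last by (F3). Now take $N=1$ and $r=0$. The coefficients of $b$ are $O(M_m)$. Multiply \eqref{eq:series} on both sides by the adjugate of $1-zT$. This shows that the coefficients of $\det(1-zT)^2a(z)$ are $O(M_m)$.

The polynomial $\det(1-zT)^2$ is a product of $2\dim V$ factors $1-\theta z$, which we remove one at a time. Let $v(z)$ be a polynomial multiple of $a(z)$. By Step~2 it converges for $|z|<1/\mu$. Suppose that $u(z)=(1-\theta z)v(z)$ has coefficients $u_m=O((m+1)^sM_m)$. If $|\theta|\le\mu$, then
\[
v_m=\sum_{j=0}^m\theta^ju_{m-j}=O\big((m+1)^{s+1}M_m\big).
\]
If $|\theta|>\mu$, then $\theta^{-j}v_{m+j}\to0$ as $j\to\infty$. Hence $v_m=-\sum_{j\ge1}\theta^{-j}u_{m+j}$, and
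\[
\|v_m\|_\iota\le C(m+1)^sM_m\sum_{j\ge1}|\theta|^{-j}(j+1)^sM_j=O\big((m+1)^sM_m\big).
\]
Each factor thus costs at most one power of $m+1$. This proves \eqref{eq:growth}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
(1) The hypothesis of Proposition~\ref{prop:criterion} holds for $H^i(X)$ because $c=0$. For $H^{2n-i}(X)$, apply this to the transpose $f^{\mathsf T}$. Transposition commutes with dynamical iteration and exchanges $\delta_i$ and $\delta_{2n-i}$. Moreover $g^*|_{H^{2n-i}(X)}$ is Poincar\'e dual to $(g^{\mathsf T})^*|_{H^i(X)}$.

(2) The map $\beta$ sends $H^{2k}_{\alg}(X)$ into $H^{2k-2}_{\alg}(E)$, on which $c$ vanishes by Lemma~\ref{lem:negligible}(4). So Proposition~\ref{prop:criterion} applies.

(3) By $D_i(X)$, Lemma~\ref{lem:control} applies with $E=X$ and $L(c)=c$. With Proposition~\ref{prop:trace} it gives
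\[
\|g^*|_{H^i(X)}\|_\iota\le C\max_t|\Tr(g^*d_t)|\le C'\delta_i(g).
\]
The last assertion follows from Lemma~\ref{lem:negligible}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Case (1) follows from Theorem~\ref{thm:A}(1) and Lemma~\ref{lem:negligible}(3). Case (2) follows from Theorem~\ref{thm:A}(2), since $D^1$ holds by Matsusaka's theorem \cite{Mat57}.

In case (3), let $\alpha,c,\beta$ be as in Proposition~\ref{prop:criterion}. The endomorphism $\alpha c\beta$ is negligible, because $\Tr(\alpha c\beta d)=\Tr(c\,\beta d\alpha)$. Hence it is nilpotent. Choose $s$ such that $E$ and the cycles defining $\alpha,c,\beta$ are defined over $\bF_{q^s}$. Let $\Phi_X$ and $\Phi_E$ be the actions of the $q^s$-Frobenius on cohomology. Then $\alpha c\beta$ commutes with $\Phi_X$, and $\beta\Phi_X=q^s\Phi_E\beta$.

The eigenvalues of $\Phi_E$ are algebraic integers. So $\beta$ kills each generalized eigenspace of $\Phi_X$ whose eigenvalue is not $q^s$ times an algebraic integer. By hypothesis, the other generalized eigenspaces are lines. They are preserved by the nilpotent map $\alpha c\beta$, so it kills them too. Thus $\alpha c\beta=0$, and Proposition~\ref{prop:criterion} applies.
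\end{proof}

\subsection{Proofs of Theorem \ref{thm:C} and Corollary \ref{cor:D}}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We keep the notation of \S\ref{subsec:universal}. For a word $w$ and $\Gamma=\Gamma(h_w)$, the projection formula gives $\zeta\Gamma^*\eta=\Theta_w^*$, where
\[
\Theta_w=(p_A\times p_B)_*\big(\pr_1^*E_1^{\kappa-1}\cdot\pr_2^*E_2\cdot\Gamma\big).
\]
This class is represented by an $a$-cycle supported on the image $S_w\subseteq A\times B$ of $|\Gamma|\cap(E_1\times E_2)$.

Let $\varphi$ be polynomial, given by a tuple $Q$ of forms of degree $d$. Clearing denominators, we may assume that their coefficients lie in $\Lambda$. Put $P_i=l_i(Q)$ and $R_i=P_i/x_0^d-u_i^0\in\Lambda$. Choose a nonempty word $w_0$ in the letters $1,\dots,r$ for which the composite of the $g_c$ is $\tau_R$.

\emph{Step 1: the counter.} For a word $w$ of length $m$, let $\ol w=(c_1,\dots,c_k)$ be the word obtained by deleting its zeros. Put $N(\ol w)=\sum_ic_ir^{k-i}$. The function $N$ is a bijection from the words in $1,\dots,r$ to the nonnegative integers, and $N(\ol w)\ge k$. On the coordinates $(z,z')$, the map $h_w$ acts by the morphism
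\[
(z,z')\mapsto(t^{N(\ol w)}z^{r^k},\,t^mz')
\]
of $\bbP^1\times\bbP^1$. Now $E_1$ lies over $(1,1)$ and $E_2$ lies over the diagonal. So $S_w$ is empty unless $N(\ol w)=m$.

Take $m=N(w_0)$, and let $k$ be the length of $w_0$. Only the $\binom mk>0$ words with $\ol w=w_0$ can then contribute. They all define the same map $h_w$, since $h_0$ commutes with the other letters. Fix one such $w$. By \eqref{eq:words},
\[
\zeta\,(f^{\Diamond m})^*\,\eta=e^{m-1}\binom mk\,\Theta_w^*.
\]
It remains to show that $\Theta_w$ is a nonzero multiple of the graph $\Gamma_\varphi$.

\emph{Step 2: the support.} The $u$-coordinates of $h_w\varpi$ are $u'=u+sR$, so that
\[
x_0^d\,u'_i=x_0^d(u_i-su_i^0)+sP_i.
\]
The right-hand side is a regular section of the pullback of $\cO_A(d)$ near $C_1$, and it restricts to $P_i$ on $C_1$. The forms $P_0,\dots,P_b$ have no common zero on $A$. Hence $[u'_0:\dots:u'_b]$ is a morphism near all of $C_1$, equal to $\pi\varphi$ on $C_1$. It follows that
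\[
S_w\subseteq\{(x,y):\pi(y)=\pi\varphi(x)\}.
\]
In particular $S_w$ is finite over $A$.

Let $\Omega\subset Z^\circ$ be the open set where $x_0$, $v$ and $u'_0$ are nonzero. It is disjoint from $C_2$, and it meets $C_1\simeq A$ in the dense open set $x_0P_0\ne0$. On $\Omega$, the map $h_w\varpi$ is a quasi-finite morphism to $Y^\circ$. The fiber product $\Gamma_\Omega=\Omega\times_{Y^\circ}Z^\circ$ is finite and flat over $\Omega$. It is therefore closed in $\Omega\times Z$, and all its components dominate $\Omega$. So its support is exactly the part over $\Omega$ of the image of $|\Gamma|$ in $Z\times Z$.

Consider a point of $\Gamma_\Omega$ whose source is $x\in C_1\cap\Omega$, and let $y\in B$ be the $B$-coordinate of its target. The target has $z=z'=t^m$ and $u$-coordinates $P_i(x)/x_0^d$. By the definition of $\varpi$, it lies on $C_2$ if and only if $\nu(y)=\nu(\varphi(x))$. When $x\in A(\ol\bk)$, this forces $y=\varphi(x)$ by \eqref{eq:generic}. Such points $x$ are Zariski dense in $A$, and every $a$-dimensional component of $S_w$ surjects onto $A$. So $\Gamma_\varphi$ is the only possible component of dimension $a$. Thus $\Theta_w=c\,\Gamma_\varphi$ for some $c\in\bQ$.

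\emph{Step 3: the multiplicity.} Let $D=\pr_{1*}(\pr_2^*E_2\cdot\Gamma)$, an effective divisor on $X$. Pushing $\Theta_w$ forward to $A$ gives
\[
c\,[A]=p_{A*}(E_1^{\kappa-1}\cdot D).
\]
Let $\widetilde\Omega\subset X$ be the preimage of $\Omega$. Since $\Gamma_\Omega\to Z^\circ$ is quasi-finite, the preimage of $C_2$ in $\Gamma_\Omega$ has dimension at most $n-2$. So any component of $D$ that meets $\widetilde\Omega$ is contracted in $Z$, and must be $E_1$. Write $D=c_1E_1+D'$ with $D'$ disjoint from $\widetilde\Omega$. Then $D'\cap E_1$ does not dominate $A$, so $D'$ contributes nothing to $c$. As $p_{A*}(E_1^\kappa)=(-1)^{\kappa-1}[A]$, we get $c=(-1)^{\kappa-1}c_1$.

Finally we show that $c_1>0$. The scheme $\widetilde\Omega\times_{Y^\circ}Z^\circ$ is finite and flat over $\widetilde\Omega$. All its components therefore dominate $\widetilde\Omega$, so it lies in the image of $|\Gamma|$ in $X\times Z$. It pairs each point of $E_1\cap\widetilde\Omega$ over $x\in A$ with the point
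\[
\big(x,\ \varphi(x),\ (1,\,P_0(x)/x_0^d,\,0,\,t^m,\,t^m)\big)\in C_2.
\]
Hence $E_1\subseteq\pr_1(|\Gamma|\cap\pr_2^{-1}E_2)$. The intersection $|\Gamma|\cap\pr_2^{-1}E_2$ has pure dimension $n-1$, so one of its components is generically finite onto $E_1$. This gives $c_1>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
We first claim that if $\chi(f|V)_\iota<\infty$ for all $\iota$, then the set of operators $(f^{\Diamond m})^*|_V$ has finite transcendence degree. Otherwise there are $m_1<m_2<\cdots$ and algebraically independent elements $\theta_1,\theta_2,\ldots\in\bQ_\ell$, where $\theta_s$ is a matrix entry of the $m_s$-th operator. Choose algebraically independent complex numbers $\theta'_s$ with $|\theta'_s|\ge m_s^{m_s}$. Complete the two families to transcendence bases of $\ol\bQ_\ell$ and $\bC$. The added sets both have the cardinality of the continuum, so some isomorphism $\iota$ sends each $\theta_s$ to $\theta'_s$. Then $\chi(f|V)_\iota=\infty$, a contradiction.

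Part (1) follows from the claim and Theorem~\ref{thm:C}, since $\zeta$ and $\eta$ are fixed matrices.

For (2) we may assume $1\le k\le a=\dim A$. Enlarge $\bk$ so that it is infinite and $H^{2k}_{\alg}(A_\bK)$ is spanned by cycles defined over $\bk$. Let $B$ be the Grassmannian of rank $a$ quotients of $\bk^{2a}$, with universal quotient $\mathcal Q$. The class $\eta(\ch_k\mathcal Q)$ is algebraic. By the claim and Theorem~\ref{thm:C}, the set of classes $\varphi^*\ch_k\mathcal Q$ has finite transcendence degree. It suffices to show that these classes and $H_A^k$ span all codimension $k$ cycle classes over $\bQ$, where $H_A$ is the hyperplane class.

A subvariety of $A_\bK$ has the same class as a subscheme defined over $\ol\bk$, taken in the same connected component of the Hilbert scheme. The Galois group of $\bk$ acts trivially on $H^{2k}_{\alg}(A_\bK)(k)$. Summing over conjugates, we are reduced to an integral subscheme $W\subset A$ of codimension $k$ over $\bk$. Choose a resolution
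\[
0\to\cE\to\mathcal L_{a-1}\to\dots\to\mathcal L_0\to\cO_W\to0
\]
in which each $\mathcal L_i$ is a sum of powers of $\cO_A(1)$. Then $\cE$ is locally free. Choose $d$ such that $\cE(d)$ is globally generated. We have
\[
\cl(W)=\ch_k(\cO_W(d))\in(-1)^a\ch_k(\cE(d))+\bQ\,H_A^k.
\]
A general section of a globally generated bundle of rank greater than $a$ vanishes nowhere. Dividing by such sections, or adding trivial summands, we replace $\cE(d)$ by a globally generated bundle of rank $a$ with the same $\ch_k$. This bundle is generated by $2a$ general sections. It is therefore $\varphi^*\mathcal Q$ for some $\bk$-morphism $\varphi\colon A\to B$, which completes the proof.
\end{proof}

\begin{thebibliography}{Tru20}

\bibitem[BS83]{BS83} S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983), 1235--1253.

\bibitem[Del74]{Del74} P.~Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES \textbf{43} (1974), 273--307.

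\bibitem[DF01]{DF01} J.~Diller and C.~Favre, \emph{Dynamics of bimeromorphic maps of surfaces}, Amer. J. Math. \textbf{123} (2001), 1135--1169.

\bibitem[Din05]{Din05} T.-C.~Dinh, \emph{Suites d'applications m\'eromorphes multivalu\'ees et courants laminaires}, J. Geom. Anal. \textbf{15} (2005), 207--227.

\bibitem[dJ96]{dJ96} A.~J.~de~Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem[ES13]{ES13} H.~Esnault and V.~Srinivas, \emph{Algebraic versus topological entropy for surfaces over finite fields}, Osaka J. Math. \textbf{50} (2013), 827--846.

\bibitem[Ful98]{Ful98} W.~Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

\bibitem[Hu19]{Hu19} F.~Hu, \emph{Cohomological and numerical dynamical degrees on abelian varieties}, Algebra Number Theory \textbf{13} (2019), 1941--1958.

\bibitem[Hu26]{Hu26} F.~Hu, \emph{Degree growth of rational and meromorphic self-maps}, arXiv:2610.18094.

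\bibitem[HT21]{HT21} F.~Hu and T.~T.~Truong, \emph{A dynamical approach to generalized Weil's Riemann hypothesis and semisimplicity}, arXiv:2102.04405.

\bibitem[Jan92]{Jan92} U.~Jannsen, \emph{Motives, numerical equivalence, and semi-simplicity}, Invent. Math. \textbf{107} (1992), 447--452.

\bibitem[KM74]{KM74} N.~M.~Katz and W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. \textbf{23} (1974), 73--77.

\bibitem[Mat57]{Mat57} T.~Matsusaka, \emph{The criteria for algebraic equivalence and the torsion group}, Amer. J. Math. \textbf{79} (1957), 53--66.

\bibitem[Sch94]{Sch94} A.~J.~Scholl, \emph{Classical motives}, Motives (Seattle, 1991), Proc. Sympos. Pure Math. \textbf{55}, Part~1, Amer. Math. Soc., 1994, 163--187.

\bibitem[Tru16]{Tru16} T.~T.~Truong, \emph{Relations between dynamical degrees, Weil's Riemann hypothesis and the standard conjectures}, arXiv:1611.01124.

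\bibitem[Tru20]{Tru20} T.~T.~Truong, \emph{Relative dynamical degrees of correspondences over a field of arbitrary characteristic}, J. Reine Angew. Math. \textbf{758} (2020), 139--182.

\bibitem[Xie24]{Xie24} J.~Xie, \emph{Numerical spectrums control cohomological spectrums}, arXiv:2412.01216.

\end{thebibliography}

\end{document}
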